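\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{key}[thm]{Key Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{notarem}[thm]{Notation and Remarks}
\newtheorem{example}[thm]{Example}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{trace}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\n}{\mathfrak n}
\newcommand{\q}{\mathfrak q}
\newcommand{\z}{\mathfrak z}
\newcommand{\ef}{\mathfrak e}
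\newcommand{\ii}{\mathfrak i}
\newcommand{\uf}{\mathfrak u}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Maximal symmetry in a quasi-isometry class]{Einstein solvmanifolds of rank one have maximal symmetry in their quasi-isometry class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gordon and Jablonski showed that an Einstein metric of negative Ricci curvature on a solvable Lie group is the most symmetric of the left-invariant metrics. When the nilradical has codimension one, we compare it with all complete Riemannian manifolds in its quasi-isometry class, with no assumption of homogeneity or cocompactness. Modulo isometries of bounded displacement, none of them has an isometry group of larger dimension. We also determine exactly which of these Einstein solvmanifolds have every quasi-isometry at bounded distance from an isometry. Both results rest on a differentiability theorem for boundary maps, in which the Einstein equation replaces the Carnot hypothesis of Pansu's theorem.
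\end{abstract}

\maketitle

By the work of B\"ohm and Lafuente \cite{BL}, every homogeneous Einstein manifold of negative Ricci curvature is an \emph{Einstein solvmanifold}: a simply-connected solvable Lie group $S$ with a left-invariant Einstein metric $g$ of negative Ricci curvature. Gordon and Jablonski \cite{GJ} proved that these metrics are maximally symmetric. That is, for each left-invariant metric $h$ on $S$ there is $\psi\in\Aut(S)$ with $\Isom(S,h)\subset\Isom(S,\psi^*g)$. They later obtained an infinitesimal version for Ricci solitons \cite{GJ2}.

In this article we ask whether $g$ remains the most symmetric metric when its competitors need not be homogeneous. Since $S$ is diffeomorphic to a Euclidean space, some memory of the group must be kept, and we keep only its large-scale geometry.

We say that $(S,g)$ has \emph{rank one} if the nilradical $N$ of $S$ has codimension one. This class contains all homogeneous Einstein manifolds of negative sectional curvature \cite{Heintze}, and the nilradical of every Einstein solvmanifold occurs in it \cite{Heber}. For a Riemannian manifold $M$, let $W(M)$ be the group of isometries of bounded displacement.

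\begin{thm}[\bf Main Theorem]\label{mt}
Let $(S,g)$ be an Einstein solvmanifold of rank one with nilradical $N$. Let $M$ be a complete connected Riemannian manifold, of any dimension, admitting a quasi-isometry $q:M\to S$.
\begin{enumerate}
\item The group $W(M)$ is compact, and
$$\dim \Isom(M)/W(M)\le\dim\Isom(S,g).$$
If the identity component of $\Isom(M)$ does not act cocompactly, then
$$\dim \Isom(M)/W(M)\le\dim\Isom(N,g)<\dim\Isom(S,g).$$
Both bounds are attained.
\item Every quasi-isometry of $(S,g)$ lies at bounded distance from an isometry if and only if $\dim S\ge3$ and the only symmetric derivations of the Lie algebra of $N$ are the multiples of the Einstein derivation. In this case there is a homomorphism $\rho:\Isom(M)\to\Isom(S,g)$ with kernel $W(M)$ such that
$$\sup\{\operatorname{dist}(q(\gamma p),\rho(\gamma)q(p)):\gamma\in\Isom(M),\ p\in M\}<\infty.$$
\end{enumerate}
\end{thm}

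If $M=(S,h)$ for a Riemannian metric $h$ bi-Lipschitz to $g$, then $W(M)$ is trivial. Thus no such metric has more Killing fields than $g$. Under the condition in (ii), the full isometry group of every such metric embeds in that of $g$.

The theorem has two limitations. We do not treat higher rank. Also, part (i) compares only dimensions, in the manner of Hsiang's degree of symmetry \cite{Hsiang}, so it does not contain the conjugacy statement of \cite{GJ}.

\subsection*{Large-scale motivations}
Pansu \cite{Pansu} proved that quasi-isometries of the quaternionic and Cayley hyperbolic spaces lie at bounded distance from isometries, and he found non-symmetric examples of the same phenomenon. His method is to differentiate the induced map of the boundary $N\cup\{\infty\}$. It requires $S$ to be of \emph{Carnot type}: the Lie algebra $\n$ must be generated by the lowest eigenspace of the derivation defining $S$. In that case, part (ii) follows quickly from \cite{Pansu,CC,CO}. What is new in (ii) is the non-Carnot case. Example~\ref{ex.six} gives an instance in dimension six.

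Outside the Carnot case, Pansu's theorem is false. For $S=\R\ltimes\R^2$ with derivation $\diag(1,2)$, the shear
\begin{equation}\label{eq.weier}
(x,y)\mapsto(x+f(y),y)
\end{equation}
is a boundary map for every $\frac12$-H\"older function $f$; see \cite{Xie}. The known substitute is differentiability along certain invariant foliations and their quotients \cite{CS,DFX2}. Dymarz, Fisher and Xie \cite{DFX1,DFX2} used it to prove conjugacy theorems for uniform groups of quasi-isometries that act coboundedly. We make no such assumption. Without it, conjugacy can fail even for real hyperbolic space \cite{Tukia}.

\subsection*{Outline of the proof of the Main Theorem}
The central point is that the Einstein equation rules out maps such as (\ref{eq.weier}).

\begin{key}\label{key}
Let $(S,g)$ be an Einstein solvmanifold of rank one with $\dim S\ge3$. The boundary map of every quasi-isometry of $S$ is differentiable at almost every point of $N$. Its differential is an automorphism of $N$ commuting with the Einstein derivation.
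\end{key}

To prove this, we blow up the boundary map at a typical point and show, one ideal at a time, that the limit is a homomorphism. The tools are Mautner's lemma and the polynomial divergence of unipotent orbits, familiar from \cite{Ratner}. At each step the obstruction is a shear with values in an abelian ideal. A non-trivial shear would produce a derivation of $\n$ of a kind that an Einstein nilradical cannot have.

For part (i), the Key Lemma embeds compact stabilizers of typical boundary points in the automorphism group of $N$. Their dimension is then at most that of the isotropy group of $g$. For part (ii), we show that a boundary map with conformal differentials is affine, except when $S$ is symmetric.

\subsection*{Organization}
Section~\ref{background} recalls the required facts about Einstein solvmanifolds and their boundaries. In Section~\ref{main} we deduce part (i) of the Main Theorem from the Key Lemma. Section~\ref{technical} contains lemmas valid on all graded nilpotent groups, and Section~\ref{keyproof} proves the Key Lemma. Part (ii) is proved in Section~\ref{rigidity}.

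\section{Background}\label{background}

Lie algebras are denoted by the fraktur letters corresponding to their groups.

\subsection{Einstein solvmanifolds of rank one}

\begin{prop}[Heber \cite{Heber}, Lauret \cite{L1,L2}]\label{prop.heb}
Up to isometry, an Einstein solvmanifold of rank one has Lie algebra $\mathfrak s=\R H\ltimes\n$, where $H\perp\n$, the derivation $D=\ad(H)|_\n$ is symmetric and positive-definite, and the Ricci operator of $(N,g)$ is
$$\Ric_N=c\,\Id+D$$
for some $c<0$. Any two left-invariant Einstein metrics on $S$ are isometric up to scaling.
\end{prop}

We always take $S$ in this form, and call $D$ the \emph{Einstein derivation}.

\begin{notarem}\label{nota}\text{}
\begin{enumerate}
\item Divide the eigenvalues of $D$ by the smallest one to obtain the \emph{weights} $1=w_1<\dots<w_m$, and write $\n=\bigoplus\n_w$. An endomorphism has \emph{weight} $k$ if it maps each $\n_w$ to $\n_{w+k}$. The components of a derivation of each weight are again derivations. We write $\Der_0$ and $\Aut_0$ for the derivations and automorphisms of weight zero.
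\item Let $K$ be the group of orthogonal automorphisms of $\n$. It commutes with $\Ric_N$, so $K\subset\Aut_0$ and $S\rtimes K\subset\Isom(S,g)$. By \cite{Wilson}, $\Isom(N,g)=N\rtimes K$. Hence
\begin{equation}\label{eq.dims}
\dim\Isom(N,g)+1=\dim N+\dim K+1\le\dim\Isom(S,g).
\end{equation}
\end{enumerate}
\end{notarem}

The first part of the next lemma is known; see \cite{Heber,Nik}. We include the proof because it is where the Einstein equation enters the Key Lemma.

\begin{lemma}\label{lem.der}\text{}
\begin{enumerate}
\item $\n$ has no non-zero derivation of negative weight, and $\Der_0$ is closed under transposition. Every symmetric derivation lies in $\Der_0$.
\item An ideal of $\Der_0$ consisting of nilpotent endomorphisms is zero.
\item $\Aut_0$ acts faithfully on $\n/[\n,\n]$.
\item Every compact subgroup of $\Aut_0$ has dimension at most $\dim K$.
\end{enumerate}
\end{lemma}

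\begin{proof}
(i) Let $\mu$ be the bracket of $\n$, and put $E.\mu=E\mu(\cdot,\cdot)-\mu(E\cdot,\cdot)-\mu(\cdot,E\cdot)$. The Ricci operator of a nilpotent group satisfies $\tr(\Ric_NE)=\frac14\langle E.\mu,\mu\rangle$ for every endomorphism $E$; see \cite{L2}. If $E$ is a derivation, then $E.\mu=0$, and so
$$\tr([D,E]E^t)=\tr(\Ric_N[E,E^t])=\tfrac14|E^t.\mu|^2.$$
If $E$ has weight $k$, the left side is a positive multiple of $k|E|^2$. This gives the first two assertions. The third follows because transposition changes the sign of the weight.

(ii) If $E$ lies in the ideal, so does the symmetric map $[E,E^t]$, which must then vanish. Thus $E$ is normal and nilpotent, hence zero.

(iii) An element of the kernel is unipotent. Its logarithm lies in the ideal $\{E\in\Der_0:E\n\subset[\n,\n]\}$, which is zero by (ii).

(iv) By (i), $\Der_0$ is the direct sum of $\mathfrak k$ and the space of symmetric derivations. The Lie algebra of a compact subgroup meets the second summand trivially.
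\end{proof}

\subsection{The boundary}
For $r>0$, let $\delta_r\in\Aut_0$ be multiplication by $r^w$ on $\n_w$. By \cite{HS}, $N$ has a left-invariant distance $d$ with $d(\delta_rx,\delta_ry)=r\,d(x,y)$. Writing $\|x\|=d(e,x)$, we have, up to multiplicative constants,
\begin{equation}\label{eq.norm}
\Big\|\exp\sum X_w\Big\|\asymp\sum|X_w|^{1/w},\qquad X_w\in\n_w.
\end{equation}
The quotient of $N$ by a graded normal subgroup inherits a distance with the same properties. The word ``Lipschitz'' will refer to these distances, and bi-Lipschitz maps are understood to be surjective.

\begin{defin}\label{def.diff}
Let $F$ be a homeomorphism between open subsets of $N$, and set
$$F_{x,r}(y)=\delta_{1/r}\big(F(x)^{-1}F(x\,\delta_ry)\big).$$
We say that $F$ is \emph{differentiable} at $x$ if, as $r\to0$, the maps $F_{x,r}$ converge uniformly on compact sets to an element $dF(x)$ of $\Aut_0$.
\end{defin}

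Differentiability is preserved by composition and inversion, and the chain rule holds.

\begin{notarem}\label{nota.bdry}
See \cite{Cornulier,DFX2} for the following.
\begin{enumerate}
\item The group $S$ has a left-invariant metric of negative curvature \cite{Heintze}. Hence $(S,g)$ is Gromov hyperbolic and $S\cup\partial S$ is a closed ball. The sphere $\partial S$ is $N\cup\{\infty\}$. On it, $N$ acts by left translations and $\exp(\R H)$ by the $\delta_r$. Each $a\in\Aut_0$ extends to an automorphism of $S$ with boundary map $a$.
\item Each quasi-isometry of $S$ induces a homeomorphism of $\partial S$. Two quasi-isometries with the same boundary map are at a distance bounded in terms of their constants.
\end{enumerate}
\end{notarem}

\begin{prop}[Pansu \cite{Pansu}]\label{prop.pansu}
If $S$ is of Carnot type and $\dim S\ge3$, the boundary map $F$ of a quasi-isometry is quasiconformal on $N\setminus F^{-1}(\infty)$ and differentiable almost everywhere. If $S$ is of Carnot type and quasi-isometric to a rank one symmetric space, then $S$ is isomorphic to the Iwasawa group of that space.
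\end{prop}

\begin{prop}[Carrasco Piaggio \cite{CP}]\label{prop.cp}
If $S$ is not of Carnot type, the boundary map of every quasi-isometry fixes $\infty$ and is a bi-Lipschitz map of $(N,d)$.
\end{prop}

\subsection{Transformation groups}

\begin{notarem}\label{nota.hyp}
Let a locally compact group $G$ act properly and isometrically on a proper geodesic hyperbolic space $X$, with limit set $\Lambda\subset\partial X$. The following facts are standard; see \cite[\S8]{Gromov} and \cite[\S3]{CCMT}.
\begin{enumerate}
\item The stabilizer of a point of $\partial X\setminus\Lambda$ is compact.
\item The subgroup fixing two distinct boundary points has a continuous homomorphism to $\R$ with compact kernel. Its absolute value is the stable translation length.
\item If $\Lambda$ has more than two points, then $G$ contains a loxodromic element, and one of two cases occurs. Either $G$ fixes exactly one boundary point and has quasi-convex orbits, or $G$ fixes none, acts minimally on $\Lambda$, and contains a non-abelian free group.
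\end{enumerate}
\end{notarem}

\begin{prop}[Newman \cite{Newman}]\label{prop.newman}
Let $U$ be a non-empty open subset of a connected manifold with a metric, and let $p\ge2$. There is $\varepsilon>0$ such that every homeomorphism of order $p$ moves some point of $U$ by at least $\varepsilon$.
\end{prop}

\section{The Main Theorem}\label{main}

In this section we assume the Key Lemma and prove part (i) of Theorem~\ref{mt}.

The manifold $M$ is Gromov hyperbolic, and we identify $\partial M$ with $\partial S$ by $q$. Then $\Isom(M)$ acts continuously on $\partial S$ by boundary maps of quasi-isometries. By~\ref{nota.bdry}(ii), the kernel of this action is $W=W(M)$. The closed subgroup $W$ moves a center of an ideal triangle by a uniformly bounded amount, so it is compact.

If $M=(S,h)$ with $h$ bi-Lipschitz to $g$, then $W$ is trivial. Indeed, an element of finite order in $W$ acts on the ball $S\cup\partial S$ and fixes the boundary. It extends by the identity to the double of the ball, and so is trivial by Proposition~\ref{prop.newman}.

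Let $G$ be the identity component of the Lie group $\Isom(M)/W$. It acts effectively on $\partial S$. It also acts properly on the proper geodesic space $X=M/W$, which is quasi-isometric to $S$.

\subsection{Stabilizers of typical points}
The fixed set of an element of $G$ is usually a null set, so the Key Lemma does not apply to stabilizers directly. We get around this with Haar measure on $G$.

\begin{lemma}\label{lem.stab}
For almost every $x\in N$, each compact subgroup $C$ of the stabilizer $G_x$ satisfies $\dim C\le\dim K$.
\end{lemma}

\begin{proof}
If $\dim S=2$, then $C$ acts effectively on a circle with a fixed point, so it has order at most two. Assume that $\dim S\ge3$.

The set of pairs $(\gamma,x)\in G\times N$ such that $\gamma x\in N$ and $\gamma$ is differentiable at $x$ is a Borel set. By the Key Lemma and Fubini's theorem, almost every $x$ has the property that almost every $\gamma\in G$ is differentiable at $x$. Fix such an $x$.

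Given $k\in G_x$, we can choose $\gamma$ so that both $\gamma$ and $\gamma k$ are differentiable at $x$. Then $k=\gamma^{-1}\circ(\gamma k)$ is differentiable at $x$. Hence $k\mapsto dk(x)$ is a homomorphism $G_x\to\Aut_0$. It is Borel, and therefore continuous.

Suppose that $k\in G_x$ has finite order $p\ge2$ and that $dk(x)=\Id$. The maps $k_{x,r}$ are conjugates of $k$, so they are homeomorphisms of order $p$ of the sphere $\partial S$. They converge to the identity on the unit ball of $N$, contrary to Proposition~\ref{prop.newman}. The kernel of $C\to\Aut_0$ is thus a torsion-free compact Lie group, hence trivial. Now apply Lemma~\ref{lem.der}(iv).
\end{proof}

\subsection{Proof of part (i)}
The orbit map $G/G_x\to\partial S$ is a continuous injection. By invariance of domain,
\begin{equation}\label{eq.orbit}
\dim G\le\dim N+\dim G_x .
\end{equation}
Let $\Lambda$ be the limit set of $G$. Every point of $X$ lies uniformly close to a complete geodesic, since this is true in $S$. Consequently, if $\Lambda=\partial S$ and the orbits of $G$ are quasi-convex, then $G$ acts cocompactly. We consider three cases.

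\smallskip
\emph{Case 1: $\Lambda\ne\partial S$.} The complement of $\Lambda$ is open, so it contains a point $x$ as in Lemma~\ref{lem.stab}. The group $G_x$ is compact by~\ref{nota.hyp}(i). Hence (\ref{eq.orbit}) gives
$$\dim G\le\dim N+\dim K=\dim\Isom(N,g).$$

\emph{Case 2: $\Lambda=\partial S$, and $G$ fixes a point $y\in\partial S$.} By~\ref{nota.hyp}(iii), the action is cocompact. Choose $x\ne y$ as in Lemma~\ref{lem.stab}. By~\ref{nota.hyp}(ii), $G_x$ has a compact subgroup of codimension at most one. By (\ref{eq.orbit}) and (\ref{eq.dims}),
$$\dim G\le\dim N+\dim K+1\le\dim\Isom(S,g).$$

\emph{Case 3: $\Lambda=\partial S$, and $G$ fixes no boundary point.} We show that $G$ is simple of real rank one; the argument is standard, compare \cite[\S5]{CCMT}.

Let $L$ be a non-trivial closed normal subgroup of $G$. A compact normal subgroup moves the points of a $G$-orbit by a bounded amount, and so acts trivially on $\Lambda$. Thus $L$ is non-compact. Its limit set is $G$-invariant, hence equal to $\partial S$. If $L$ fixed a boundary point, that point would be unique and thus fixed by $G$. So $L$ fixes no boundary point, and it contains a loxodromic element and a non-abelian free group.

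It follows that $G$ is semisimple with trivial center and no compact factors. It is simple, because a second factor would fix the endpoints of a loxodromic element of the first.

Let $\gamma=kau$ be the decomposition of a loxodromic element into commuting elliptic, real semisimple and unipotent parts. All three parts fix the endpoints of $\gamma$. The element $k$ has stable translation length zero, and so does $u$, which is conjugate to $u^2$. By~\ref{nota.hyp}(ii), $a$ is loxodromic. Let $A$ be a maximal connected split torus containing $a$. It fixes the endpoints of $a$, so $\dim A=1$, again by~\ref{nota.hyp}(ii).

The Cartan decomposition of $G$ now shows that an orbit map induces a quasi-isometric embedding of the symmetric space $Y$ of $G$ in $X$. The orbits are therefore quasi-convex, the action is cocompact, and $S$ is quasi-isometric to $Y$. Since $G$ moves $\infty$, Proposition~\ref{prop.cp} shows that $S$ is of Carnot type. By Propositions~\ref{prop.pansu} and~\ref{prop.heb}, $(S,g)$ is isometric to $Y$ up to scaling. Thus $\dim G=\dim\Isom(S,g)$.

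\smallskip
This proves both inequalities, since a non-cocompact action falls under Case 1. The first bound is attained by $g$. For the second, take $h=e^{2f}g$, where $f$ is a compactly supported function on $S/N\cong\R$ chosen so that $h$ has non-constant scalar curvature. Then $N\rtimes K\subset\Isom(S,h)$. The set where the scalar curvatures of $h$ and $g$ differ is non-empty, is invariant under $\Isom(S,h)$, and lies at bounded distance from $N$. Hence $\Isom(S,h)$ does not act cocompactly. \qed

\section{Technical lemmas on Lipschitz maps}\label{technical}

The Einstein condition is not used in this section. We let $Q$ be $N$ or one of its graded quotients.

\subsection{Equivariance along subgroups}
The first lemma is a form of the Mautner phenomenon.

\begin{lemma}\label{lem.mautner}
Let $f$ be a map from $Q$ to a metric space such that
$$\sup_x\operatorname{dist}(f(xh),f(x))\to0\quad\text{as }h\to e.$$
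Then the Lie algebra $\uf$ of the closed subgroup $\{u:f(xu)=f(x)\text{ for all }x\}$ is an ideal.
\end{lemma}

\begin{proof}
After dividing by the largest ideal of $\q$ contained in $\uf$, we may assume that $\uf$ contains no non-zero ideal. Suppose that $\uf\neq0$, and choose $0\ne X\in\uf$ in the smallest possible term of the ascending central series. Then $X$ is not central. Since $\ad X$ is nilpotent, there is $Y$ with $[X,Y]\ne0$ and $[X,[X,Y]]=0$. For $s>0$, put
$$u_s=\exp(sX)\exp(tY/s)\exp(-sX)=\exp(tY/s+t[X,Y]).$$
We have $f(xu_s)=f(x\exp(sX)\exp(tY/s))$ and $f(x\exp(sX))=f(x)$. Hence $f(xu_s)\to f(x)$ as $s\to\infty$. Thus $[X,Y]\in\uf$, contrary to the choice of $X$.
\end{proof}

\begin{notarem}\label{nota.c}
For a Lipschitz map $T:Q\to Q$, write
$$c(x,y)=c_T(x,y)=T(x)^{-1}T(xy).$$
Then $\|c(x,y)\|\le C\|y\|$ and $c(x,yz)=c(x,y)\,c(xy,z)$. The elements $p$ for which $c(x,p)$ does not depend on $x$ form a closed subgroup, on which $\varphi(p)=c(x,p)$ is a continuous homomorphism. Let $\ef(T)$ be the largest graded subspace of the Lie algebra of this subgroup. It is a subalgebra.
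\end{notarem}

\begin{lemma}\label{lem.line}
Let $T:Q\to Q$ be Lipschitz and let $Y\in\q_w$. If $t\mapsto c(x,\exp tY)$ is a one-parameter subgroup for every $x$, then $Y\in\ef(T)$.
\end{lemma}

\begin{proof}
Write $c(x,\exp tY)=\exp tY'(x)$. We have $\|\exp tY'(x)\|\le C|t|^{1/w}$ for all $t$, so $Y'(x)\in\q_w$ by (\ref{eq.norm}). The map $\delta_{1/r}\circ T\circ\delta_r$ has the same Lipschitz constant as $T$, and it sends
$$\delta_{1/r}(x)\exp Y\quad\text{to}\quad\delta_{1/r}(T(x))\exp Y'(x).$$
Comparing two points $x,x'$ and letting $r\to\infty$ gives $Y'(x)=Y'(x')$.
\end{proof}

\begin{lemma}\label{lem.ideal}
For every Lipschitz map $T:Q\to Q$, the subalgebra $\ef=\ef(T)$ is an ideal. If $T(e)=e$, then for $p\in\exp\ef$ and $y\in Q$,
\begin{equation}\label{eq.equiv}
T(py)=T(p)T(y)\qquad\text{and}\qquad T(y)^{-1}T(p)T(y)=T(y^{-1}py).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $y$ normalizes $\ef$, and let $p=\exp sX$ with $X\in\ef$. Then
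$$c(xp,y)=\varphi(p)^{-1}\,c(x,y)\,\varphi(y^{-1}py).$$
In exponential coordinates, the right side is a polynomial in $s$ and the left side is bounded. Hence
\begin{equation}\label{eq.inv}
c(xp,y)=c(x,y).
\end{equation}
The bounded map $f=c(\cdot,y)$ satisfies the hypothesis of Lemma~\ref{lem.mautner}, because
$$c(xh,y)=c(x,h)^{-1}\,c(x,y)\,c(xy,y^{-1}hy).$$
Therefore (\ref{eq.inv}) holds for all $p\in\exp\ii$, where $\ii$ is the graded ideal generated by $\ef$.

If $\ef\ne\ii$, then by nilpotency there is a homogeneous $Y\in\ii\setminus\ef$ normalizing $\ef$. Taking $y=\exp tY$ and $p=\exp sY$ in (\ref{eq.inv}), we see that $t\mapsto c(x,\exp tY)$ is a one-parameter subgroup. Lemma~\ref{lem.line} gives $Y\in\ef$, a contradiction.

Thus $\ef$ is an ideal, and (\ref{eq.inv}) holds for all $y$. The case $x=e$ is the first identity in (\ref{eq.equiv}). The second follows from $T(py)=T(y)T(y^{-1}py)$.
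\end{proof}

\subsection{A chain of invariant quotients}

\begin{notarem}\label{nota.chain}
Let $\ii_j$ be the ideal generated by $\n_{w_1},\dots,\n_{w_j}$, so that $0=\ii_0\subset\ii_1\subset\dots\subset\ii_m=\n$. These ideals are invariant under $\Der_0$. Put $Q_j=N/I_{j-1}$.

All weights of $Q_j$ are at least $w_j$. Let $V_j\subset\q_j$ be the subspace of weight $w_j$, which may be zero. It generates the ideal $\ii_j/\ii_{j-1}$. Since $\ii_{j-1}\cap\n_{w_j}=[\n,\n]\cap\n_{w_j}$, we have
$$\n/[\n,\n]=V_1\oplus\dots\oplus V_m.$$
Let $\pi_j:Q_j\to V_j$ be the homomorphism given by the component of weight $w_j$ of the logarithm. Fix a basis $\mathcal B_j$ of $V_j$.
\end{notarem}

\begin{lemma}\label{lem.descend}
A Lipschitz map $T:N\to N$ induces a Lipschitz map $T_j:Q_j\to Q_j$. For $X\in V_j$, the components of $\log c_{T_j}(x,\exp tX)$ of weight greater than $w_j$ are $o(t)$ as $t\to0$, and the function $t\mapsto\pi_jT_j(x\exp tX)$ is Lipschitz in the Euclidean sense.
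\end{lemma}

\begin{proof}
Let $f:N\to Q_j$ be the composition of $T$ with the projection, and let $X\in\n_v$ with $v<w_j$. By (\ref{eq.norm}), every component of $\log\big(f(x)^{-1}f(x\exp tX)\big)$ is $O(|t|^{w_j/v})$ as $t\to0$. So $t\mapsto f(x\exp tX)$ has derivative zero everywhere and is constant. By Lemma~\ref{lem.mautner}, $f$ is constant on the cosets of $I_{j-1}$. The induced map is Lipschitz for the quotient distance, and the remaining assertions follow from (\ref{eq.norm}).
\end{proof}

If $T$ is bi-Lipschitz, the lemma also applies to $T^{-1}$. So $T$ permutes the cosets of each $I_j$, and each $T_j$ is bi-Lipschitz.

\section{Proof of the Key Lemma}\label{keyproof}

By Propositions~\ref{prop.pansu} and~\ref{prop.cp}, it suffices to prove the following.

\begin{thm}\label{thm.diff}
Let $N$ be the nilradical of an Einstein solvmanifold, graded by the Einstein derivation. Then every bi-Lipschitz map of $(N,d)$ is differentiable almost everywhere.
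\end{thm}

\subsection{Einstein nilradicals have no shears}

\begin{lemma}\label{lem.shear}
Let $\ii$ be an ideal of $\n$ invariant under $\Der_0$, and let $\z$ be the center of $\ii$. Let $U:N\to\z$ be constant on the cosets of $I$, with $U(e)=0$. If $\Sigma(y)=y\exp U(y)$ is Lipschitz, then $U=0$.
\end{lemma}

\begin{proof}
Note that $\z$ is an abelian ideal of $\n$, invariant under $\Der_0$ and in particular graded. We have
$$c_\Sigma(y,h)=h\exp\big(U(yh)-\Ad(h^{-1})U(y)\big).$$
Hence, for each weight $u$,
\begin{equation}\label{eq.shear}
\big|\big(U(yh)-\Ad(h^{-1})U(y)\big)_u\big|\le C\|h\|^u.
\end{equation}
This estimate, and constancy on the cosets of $I$, are inherited by the smooth functions $y\mapsto\int\chi(z)U(zy)\,dz$, where $\chi$ runs through an approximate identity. It is therefore enough to show that a \emph{smooth} $U$ with these two properties satisfies $U(y)=\Ad(y^{-1})U(e)$.

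View $X\in\n$ as a left-invariant vector field, and put $\nabla_XU=XU+[X,U]$. Then $[\nabla_X,\nabla_Y]=\nabla_{[X,Y]}$, and we must show that $\nabla U=0$. Take $h=\exp tX$ in (\ref{eq.shear}), with $X\in\n_v$, and differentiate at $t=0$. We find that $\nabla_XU$ has no component of weight greater than $v$. Moreover, $\nabla_XU=0$ for $X\in\ii$. Thus $\nabla U$ takes values in the graded vector space
$$\mathcal L=\Big\{\beta\in\operatorname{Hom}(\n,\z):\ \beta(\ii)=0,\ \ \beta(\n_v)\subset\bigoplus_{u\le v}\n_u\text{ for all }v\Big\}.$$

Suppose that $\nabla U\ne0$. Since $\nabla$ commutes with left translations, we may assume that $\nabla U(e)\ne0$. Decompose the Taylor series of $U$ at $e$, in exponential coordinates, into eigenfunctions of the operators $U\mapsto\delta_r^{-1}\circ U\circ\delta_r$. Each term is a polynomial, because the weights are positive. The operator $\nabla$ is equivariant under dilations, and $\mathcal L$ is invariant under conjugation by them. So for each term $P$, the polynomial $\nabla P$ takes values in $\mathcal L$. For at least one term, $\nabla P\ne0$.

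If $\nabla P$ is not constant, then its derivative along some homogeneous right-invariant vector field is non-zero. Such a field commutes with $\nabla$ and lowers the weighted degree of a polynomial by at least one. After finitely many such derivatives, we reach a polynomial $P$ for which $\nabla P$ is a non-zero constant $\beta\in\mathcal L$. Then
$$\beta[X,Y]=\nabla_X\nabla_YP-\nabla_Y\nabla_XP=[X,\beta Y]+[\beta X,Y],$$
so $\beta$ is a derivation.

By the definition of $\mathcal L$, $\beta$ has no component of positive weight. By Lemma~\ref{lem.der}(i), it has none of negative weight. Hence it lies in
$$\{E\in\Der_0:E\n\subset\z,\ E\ii=0\}.$$
This is an ideal of $\Der_0$ whose elements have square zero. By Lemma~\ref{lem.der}(ii), $\beta=0$, a contradiction.
\end{proof}

\subsection{Recognizing automorphisms}

\begin{prop}\label{prop.aut}
Let $T:N\to N$ be bi-Lipschitz with $T(e)=e$. Suppose that $t\mapsto\pi_jT_j(x\exp tX)$ is affine for all $j$, all $X\in\mathcal B_j$ and all $x\in Q_j$. Then $T\in\Aut_0$.
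\end{prop}

\begin{proof}
Let $X\in\mathcal B_j$. By the hypothesis and Lemma~\ref{lem.descend}, the curve $t\mapsto c_{T_j}(x,\exp tX)$ has constant left logarithmic derivative, so it is a one-parameter subgroup. Lemmas~\ref{lem.line} and~\ref{lem.ideal} give
\begin{equation}\label{eq.quot}
\ii_j/\ii_{j-1}\subset\ef(T_j).
\end{equation}

We prove by induction that $\ii_j\subset\ef(T)$. Assume that $\ii=\ii_{j-1}$ lies in $\ef(T)$. Then $T$ restricts to an automorphism of $I$. Fix $a\in I_j$, and set
$$T^a(x)=T(a)^{-1}T(ax).$$
This map is bi-Lipschitz and fixes $e$. Since $c_{T^a}(x,y)=c_T(ax,y)$, we have $\ii\subset\ef(T^a)$, and $T^a=T$ on $I$.

Consider the element $T(x)^{-1}T^a(x)$. It lies in $I$, by (\ref{eq.quot}) and the first identity of (\ref{eq.equiv}) for $T_j$. The second identity, applied to both $T$ and $T^a$, shows that $T(x)$ and $T^a(x)$ induce the same conjugation on $T(I)=I$. Hence $T(x)^{-1}T^a(x)$ is central in $I$.

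The Lipschitz map $\Sigma=T^a\circ T^{-1}$ therefore has the form $\Sigma(y)=y\exp U(y)$, where $U$ takes values in the center of $\ii$ and $U(e)=0$. Also $\Sigma(yp)=\Sigma(y)p$ for $p\in I$, so $U$ is constant on the cosets of $I$. By Lemma~\ref{lem.shear}, $\Sigma$ is the identity. That is,
$$T(ax)=T(a)T(x)\qquad\text{for all }a\in I_j,\ x\in N.$$
In particular, $T$ is a homomorphism on $I_j$. For homogeneous $Y\in\ii_j$,
$$c_T(x,\exp tY)=T(x)^{-1}\,T\big(x\exp(tY)x^{-1}\big)\,T(x)$$
is then a one-parameter subgroup. By Lemma~\ref{lem.line}, $\ii_j\subset\ef(T)$.

Taking $j=m$, we see that $T$ is an automorphism. Being Lipschitz, it preserves each $\n_w$, by (\ref{eq.norm}).
\end{proof}

\subsection{Blowing up}

\begin{proof}[Proof of Theorem~\ref{thm.diff}]
Let $F:N\to N$ be bi-Lipschitz. For $X\in\mathcal B_j$ and $x\in Q_j$, put
$$A_j(x)X=\frac{d}{dt}\Big|_{t=0}\pi_jF_j(x\exp tX)$$
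if the derivative exists, and $A_j(x)X=0$ otherwise. Extend $A_j(x)$ linearly to $V_j$. By Lemma~\ref{lem.descend}, $A_j$ is a bounded Borel function, and
\begin{equation}\label{eq.ftc}
\pi_j\,c_{F_j}(x,\exp tX)=\int_0^tA_j(x\exp sX)X\,ds,\qquad X\in\mathcal B_j.
\end{equation}
We also view $A_j$ as a function on $N$. Haar measure on $(N,d)$ is doubling, so almost every $x\in N$ is a Lebesgue point of all the $A_j$. Fix such a point.

The maps $F_{x,r}$ fix $e$ and are uniformly bi-Lipschitz. So every sequence $r\to0$ has a subsequence along which they converge, uniformly on compact sets, to a bi-Lipschitz map $T$. Equation~(\ref{eq.ftc}) holds for $F_{x,r}$ with $A_j$ replaced by $y\mapsto A_j(x\,\delta_ry)$, and these functions tend to the constant $A_j(x)$ in $L^1_{\rm loc}$. Hence
$$\pi_j\,c_{T_j}(y,\exp tX)=tA_j(x)X,\qquad X\in\mathcal B_j.$$
For each $t$, this holds for almost every $y$, and so for every $y$ by continuity.

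By Proposition~\ref{prop.aut}, $T\in\Aut_0$, and $T$ acts on $\n/[\n,\n]$ by $\bigoplus A_j(x)$. By Lemma~\ref{lem.der}(iii), there is only one such element. The limit is thus independent of the subsequence, and $F$ is differentiable at $x$.
\end{proof}

\section{Rigidity of quasi-isometries}\label{rigidity}

We now prove part (ii) of the Main Theorem. A map of $N$ is called \emph{affine} if it belongs to $N\rtimes\Aut_0$. We use two results on Carnot groups with their Carnot--Carath\'eodory distances.

\begin{prop}\label{prop.conf}\text{}
\begin{enumerate}
\item {\rm (See \cite{KL}.)} An isometry of a Carnot group fixing the identity is an automorphism.
\item {\rm (See \cite{CC,CCLO,CO}.)} Let $F$ be a quasiconformal map between connected open subsets of a Carnot group, whose Pansu differential is a similarity almost everywhere. Then $F$ is the restriction of an affine map, unless the group is the Iwasawa nilpotent group of a simple Lie group of real rank one.
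\end{enumerate}
\end{prop}

\begin{lemma}\label{lem.leaf}
Let $F:N\to N$ be bi-Lipschitz, let $V_j\ne0$ carry an inner product, and let $P\subset Q_j$ be the subgroup generated by $\exp V_j$. Suppose that, almost everywhere, $A_j(x)$ is $\nu(x)$ times an orthogonal map, where $\nu$ is constant on each coset $xP$ and positive almost everywhere. Then $V_j\subset\ef(F_j)$. In particular, $A_j$ is constant.
\end{lemma}

\begin{proof}
The group $P$ is a Carnot group, on which $d^{w_j}$ is comparable to the Carnot--Carath\'eodory distance. By Lemma~\ref{lem.descend}, $F_j$ and its inverse send the curves $x\exp tX$, $X\in V_j$, to locally Lipschitz curves tangent to the left-invariant distribution $V_j$. Hence $p\mapsto c_{F_j}(x,p)$ is a bi-Lipschitz map of $P$.

By Fubini's theorem, for almost every $x$ the Pansu differential of this map is almost everywhere a similarity of ratio $\nu(x)$. The map is then $\nu(x)$-Lipschitz for the Carnot--Carath\'eodory distance, and its inverse is $\nu(x)^{-1}$-Lipschitz. So it is an isometry followed by a dilation, and hence an automorphism by Proposition~\ref{prop.conf}(i). By continuity, it is a homomorphism for every $x$. Now apply Lemma~\ref{lem.line}.
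\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt}(ii)]
\emph{Sufficiency.} By hypothesis and Lemma~\ref{lem.der}(i), $\Der_0=\R D\oplus\mathfrak k$. The algebraic group $\Aut_0$ has finitely many components. So it is the product of the dilations and the compact group
$$K'=\{a\in\Aut_0:|\det a|=1\}.$$
By the theorem of Gordon and Jablonski \cite{GJ}, there is $\psi\in\Aut(S)$ such that $\psi^*g$ is $K'$-invariant. Every affine map is then the boundary map of an isometry of $\psi^*g$. Since $\psi^*g$ is isometric to $g$, it suffices by~\ref{nota.bdry}(ii) to show that the boundary map $F$ of any quasi-isometry is affine.

Choose a $K'$-invariant inner product on each $V_j$. By the Key Lemma, for almost every $x$,
$$dF(x)=\delta_{\lambda(x)}\,k(x)\qquad\text{with }\lambda(x)>0,\ k(x)\in K'.$$

Suppose first that $S$ is of Carnot type. By Proposition~\ref{prop.conf}(ii), $F$ is affine unless $S$ is an Iwasawa group. In that case $g$ is symmetric, by Proposition~\ref{prop.heb}. The hypothesis excludes the real and complex hyperbolic spaces. For the quaternionic and Cayley hyperbolic spaces, the required conclusion is Pansu's rigidity theorem \cite{Pansu}.

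Suppose next that $S$ is not of Carnot type. Then $F$ is bi-Lipschitz, and $V_i\ne0$ for some $i\ge2$. Almost everywhere,
$$|\det A_i(x)|=\lambda(x)^{w_i\dim V_i}.$$
Since $A_i$ is a function on $Q_i$, we may take $\lambda$ to be constant on the cosets of $I_1$. Lemma~\ref{lem.leaf}, with $j=1$, shows that $A_1$ is constant. Hence $\lambda$ is constant almost everywhere. The lemma now applies to every non-zero $V_j$. By Proposition~\ref{prop.aut}, the map $x\mapsto F(e)^{-1}F(x)$ lies in $\Aut_0$, so $F$ is affine.

\emph{The homomorphism $\rho$.} For $\gamma\in\Isom(M)$, let $\rho(\gamma)$ be the isometry of $(S,g)$ with the same boundary map. It is unique, because $W(S,g)$ is trivial. So $\rho$ is a homomorphism with kernel $W(M)$. The quasi-isometries of $S$ induced by the elements $\gamma$ have uniform constants, so the estimate follows from~\ref{nota.bdry}(ii).

\emph{Necessity.} If $\dim S=2$, every diffeomorphism of the circle is the boundary map of a quasi-isometry, so rigidity fails.

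Now assume rigidity, and let $E$ be a symmetric derivation. Then $\exp E\in\Aut_0$ is the boundary map of an isometry $\sigma$. Since $\sigma$ fixes $e$ and $\infty$, the orbit of the identity of $S$ under its powers stays at bounded distance from the geodesic $\exp(\R H)$. So there are $t_n\in\R$ such that the isometries $\exp(t_nH)\sigma^n$ lie in a compact subset of $\Isom(S,g)$. Their boundary maps $\exp(t_nD+nE)$ are therefore bounded, together with their inverses. Thus the symmetric maps $t_nD+nE$ are bounded, which forces $E\in\R D$.
\end{proof}

\begin{example}\label{ex.six}
Let $\n$ have orthonormal basis $e_1,\dots,e_5$ and non-zero brackets
\begin{align*}
[e_1,e_2]&=\sqrt3\,e_3,&[e_1,e_3]&=\sqrt3\,e_4,\\
[e_1,e_4]&=\sqrt2\,e_5,&[e_2,e_3]&=\sqrt2\,e_5.
\end{align*}
This is one of the known nilsolitons of dimension five. Indeed,
$$\Ric_N=\tfrac12\diag(-8,-5,-2,1,4)=-\tfrac{11}2\Id+\tfrac32\diag(1,2,3,4,5).$$
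The associated six-dimensional Einstein solvmanifold $S$ is not of Carnot type. The brackets show that $\Aut_0=\{\diag(t,t^2,t^3,t^4,t^5):t\ne0\}$. By the proof above, the group of quasi-isometries of $S$, modulo bounded distance, is
$$\Isom(S,g)=S\rtimes\Z/2\Z.$$
The isometry group of every Riemannian metric on $S$ that is bi-Lipschitz to $g$ embeds in this group.
\end{example}

Theorem~\ref{thm.diff} holds for the nilradical of every Einstein solvmanifold. We used the rank one hypothesis to pass between quasi-isometries of $S$ and maps of $N$.

\begin{question}
Does the inequality $\dim\Isom(M)/W(M)\le\dim\Isom(S,g)$ hold for Einstein solvmanifolds of every rank?
\end{question}

\end{document}
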